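\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title{Fourier Projections of Maximal Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
It is shown that there are $n$-dimensional translation-invariant spaces of real
trigonometric polynomials on the circle with projection constant $(1-o(1))\sqrt n$,
asymptotically the largest value possible for any normed space. In particular,
Bourgain's question on the $L_1$-norm of exponential sums has the answer~$1$, even
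for cosine sums. More generally, every centered law of variance at most one is a
limit law of normalized cosine sums. The same construction gives the asymptotically
best constant in Lewis' bound for projections in $L_p$.
\end{abstract}

\section{Introduction and the main results}

This paper determines how large the norm of a minimal projection can asymptotically
be in two classical settings: for trigonometric polynomials on the circle, and for
subspaces of $L_p$.

The projection constant of an $n$-dimensional space is at most $\sqrt n$ [KS].
K\"onig and Tomczak-Jaegermann [KT] stated a finer bound, attained exactly when there
is a system of equiangular lines of the largest conceivable size. A gap in their
argument was found later (see [CL]), and a complete proof is given in [DL]. Over the
complex field such systems are now reported to exist in every dimension, by work of
Radchenko and Wheeler (see the account in [V]). For the present state of the real
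case see [DL2], [KMMP].

The nearly extremal spaces of K\"onig [K] come from finite fields. For the oldest
minimal projections, the Fourier projections on the circle, the question whether
$\sqrt n$ can be approached is a problem of Bourgain [B], who met it in the spectral
theory of rank one transformations: is
\begin{equation}\label{bourgain}
\sup_{n\ge2}\ \sup_{k_1<\dots<k_n}\ \frac1{\sqrt n}
\int_0^1\Bigl|\sum_{j=1}^n e^{2\pi ik_jx}\Bigr|\,dx
\end{equation}
equal to $1$? Aistleitner [A] obtained the lower bound $\sqrt\pi/2$. An affirmative
answer by means of Singer sets was announced in [EA]; we have not verified that
argument and do not use it. For cosine sums, which correspond to real spaces,
lacunary frequencies give the ratio $\sqrt{2/\pi}$ [SZ].

For $n$-dimensional subspaces of $L_p$, Lewis [L] proved the bound $n^{|1/2-1/p|}$.
The order is correct, by examples going back to Sobczyk [S]; see also [KLL]. As far
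as we know, the best constant has not been determined.

\bigskip

The scalars may be real or complex. For a subspace $E$ of a Banach space $X$, let
$\la(E,X)$ be the infimum of the norms of projections from $X$ onto $E$, and let
$\la(E)$ be the supremum of $\la(E,X)$ over all $X\supset E$. Let $\la_p(n)$ be the
supremum of $\la(E,L_p(\mu))$ over all measures $\mu$ and all $n$-dimensional
$E\subset L_p(\mu)$.

Put $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. Compact groups carry their Haar probability
measure. For a finite set $\La$ of characters, $D_\La$ is their sum and $E_\La$ is
their span; thus $D_\La(\xi)=\sum_{t\in\La}e(t\cdot\xi)$ for $\La\subset\Z^k$. We call
$\La$ {\em symmetric} if $\La=-\La$. Then $D_\La$ is real, and over the real field
$E_\La$ means the space of real-valued members of the span. Over either field
$\dim E_\La=|\La|$.

For $1<p<\infty$, $p\ne2$, put
\[
q=\max\Bigl(p,\frac p{p-1}\Bigr),\qquad
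c_p=\max_{0\le\theta\le1}\theta^{1/q}(1-\theta)^{1/2}
=\Bigl(\frac2{q+2}\Bigr)^{1/q}\Bigl(\frac q{q+2}\Bigr)^{1/2}.
\]

\begin{thm}\label{main}
Over both fields the following holds as $n\to\infty$.

{\bf (a)} There are symmetric sets $\La_n\subset\Z$ with $|\La_n|=n$ such that the
spaces $E_{\La_n}\subset C(\T)$ satisfy
\[
\sqrt n\ \ge\ \la(E_{\La_n})\ \ge\ \|D_{\La_n}\|_1=(1-o(1))\sqrt n .
\]

{\bf (b)} For $1<p<\infty$, $p\neq2$,
\[
\la_p(n)=(c_p+o(1))\,n^{|1/2-1/p|}.
\]
This value is asymptotically attained by Fourier projections on finite abelian groups
of order $(1+o(1))(q+2)n/2$.
\end{thm}

\noindent{\bf Remarks\ }
{\bf (i)} By (a), the supremum (\ref{bourgain}) equals $1$. Moreover, there are sums
$\sum_{j=1}^m\cos2\pi k_jx$, with distinct positive $k_j$, whose $L_1$-norm is
$1-o(1)$ times their $L_2$-norm.

{\bf (ii)} Since $c_p<1$, Lewis' bound is never asymptotically attained for
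$1<p<\infty$, $p\ne2$, in contrast with the bound of Kadec and Snobar.

{\bf (iii)} We obtain no rate of convergence in (a), and no new exact value of the
maximal real projection constant.

\bigskip

Part (a) is one case of a description of all limit laws of cosine sums. For a real
function $f$ on a probability space and a law $\nu$ on $\R$, let $W(f,\nu)$ be the
infimum of $\|X-Y\|_2$ over all pairs of random variables where $X$ has the law of
$f$ and $Y$ has the law $\nu$. We shall use that
$|W(f,\nu)-W(g,\nu)|\le\|f-g\|_2$, and that for uniformly bounded functions weak
convergence of the laws implies convergence in this distance.

\begin{thm}\label{laws}
Let $\nu$ be a law on $\R$ with mean $0$ and variance $1$. There are symmetric sets
$\La_n\subset\Z$ with $|\La_n|=n$ and
\[
W(n^{-1/2}D_{\La_n},\nu)\longrightarrow0 .
\]
Consequently, the weak limits as $n\to\infty$ of the laws of $n^{-1/2}D_{\La_n}$, with
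$\La_n$ symmetric of size $n$, are exactly the laws with mean $0$ and variance at
most~$1$.
\end{thm}

Quadratic phases with disjoint frequency ranges are a classical source of flat
polynomials; see Kahane [Ka]. Three devices used below are recalled from the 2026
OpenAI preprints [O] on flat polynomials with coefficients $\pm1$, and should be
credited there. They are the evaluation of a real function of many variables along
quadratic phases, the adjustment of amplitudes by products of linear forms, and the
packing of frequency ranges by a hypergraph matching. We cite those preprints from
memory and use no result from them. These devices control the modulus of a Fourier
transform, and may well suffice for (\ref{bourgain}) alone. The new step here is a
construction symmetric in a function and its transform, in which harmonics are
superposed on both sides. It controls the values of the transform, which is what real
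spaces and Theorem~\ref{laws} require.

\section{Projection constants and invariance}

This section reduces the lower bounds in Theorem~\ref{main} to estimates for
$\|D_\La\|_1$, and proves the upper bound in (b). The first lemma is the usual
averaging argument [R].

\begin{lemma}\label{average}
Let $\La$ be a finite symmetric set of characters of a compact abelian group $\Gamma$.
Then $\la(E_\La,C(\Gamma))=\|D_\La\|_1$. If $\Gamma$ is finite, then
\[
\la(E_\La,L_p(\Gamma))\ge|\Gamma|^{-1/q}\|D_\La\|_1 .
\]
\end{lemma}

\begin{proof}
Average a projection onto $E_\La$ over the translations. This does not increase the
norm, and gives a projection commuting with translations, which must be
$Pf=D_\La*f$. The norm of $P$ on $C(\Gamma)$ is $\|D_\La\|_1$.

Now let $\Gamma$ be finite. As $P$ is self-adjoint, it has the same norm on $L_p$ and
on $L_q$. For $g=\sgn D_\La$ we have $\|g\|_q\le1$ and $Pg(0)=\|D_\La\|_1$. Hence
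$\|Pg\|_q\ge|\Gamma|^{-1/q}\|D_\La\|_1$.
\end{proof}

The upper estimate uses the same projection as [L], but avoids interpolation.

\begin{prop}\label{upper}
For $1<p<\infty$, $p\ne2$, we have $\la_p(n)\le(c_p+o(1))\,n^{1/2-1/q}$.
\end{prop}

\begin{proof}
Let $E\subset L_p(\mu)$ have dimension $n$. Restriction to the support of $E$ is a
projection of norm one. By Lewis' theorem ([L]; see also [W, III.B]), after this
restriction and an isometric change of density, $\mu$ is a probability measure and
$E$ has a basis $f_1,\dots,f_n$, orthonormal in $L_2(\mu)$, with $\sum|f_j|^2\equiv n$.

Let $P$ be the orthogonal projection onto $E$, and let $q'=q/(q-1)$. Given
$g\in L_p$, we can write $Pg=\ip gf f$ with $f\in E$ and $\|f\|_2=1$. Therefore
\[
\|Pg\|_p\le\|g\|_p\,\|f\|_q\,\|f\|_{q'} .
\]
We have $|f|\le\sqrt n$. Let $\theta$ be the integral of $|f|^2$ over
$\{|f|>n^{1/4}\}$. Splitting $f$ at this level gives
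\[
\|f\|_q^q\le\theta\, n^{(q-2)/2}+n^{(q-2)/4},\qquad
\|f\|_{q'}\le(1-\theta)^{1/2}+n^{-(2-q')/(4q')} .
\]
So $\|f\|_q\|f\|_{q'}\le(\theta^{1/q}(1-\theta)^{1/2}+o(1))\,n^{1/2-1/q}$, uniformly in
$\theta$.
\end{proof}

\section{Dirichlet kernels with prescribed distribution}

All the lower bounds come from one construction. Write $\T_N=N^{-1}\Z/\Z$. The dual
group of $\T_N^k$ is $(\Z/N\Z)^k$.

\begin{prop}\label{construction}
Let $0<\theta<1$ and $\eta>0$, and let $\nu$ have mean $0$ and variance $1$. There is
$k$ such that for every sufficiently large $N$ there are symmetric sets
$\La\subset I\subset\Z^k$ with the following properties.

{\bf (i)} The elements of $I$ are distinct modulo $N$, and
\[
|I|\ge(1-\eta)N^k,\qquad \bigl||\La|-\theta N^k\bigr|\le\eta N^k .
\]

{\bf (ii)} The function
\[
H=\frac{D_\La-\theta D_I}{\sqrt{\theta(1-\theta)N^k}}
\]
satisfies $W(H,\nu)\le\eta$, both on $\T^k$ and on $\T_N^k$.
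\end{prop}

The idea is as follows. We take a trigonometric polynomial $F$ which is nearly a
centered indicator function, and another one, $G$, whose law is nearly $\nu$. For each
pair consisting of a frequency $a$ of $F$ and a frequency $b$ of $G$ we form a wave
with quadratic phase. Its coefficients fill a box depending only on $b$, and its
transform is concentrated on a box depending only on $a$. Summing over $a$ produces
values of $F$ as coefficients. Summing over $b$ produces values of $G$ as the
transform. Four lemmas are needed to arrange this.

Call a finite nonempty set $A\subset\Z^d\setminus\{0\}$ {\em simple} if $A=-A$ and any
two elements which are neither equal nor opposite are linearly independent. A
{\em simple polynomial} is a function
\[
F(x)=\sum_{a\in A}f_a\,e(\ip ax),\qquad x\in\T^d,
\]
where $A$ is simple and the $f_a=f_{-a}$ are real and nonzero. It is real, even, and
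has mean zero. Put $X_d(x)=(2/d)^{1/2}\sum_{j=1}^d\cos2\pi x_j$, and let $\zeta$ be a
standard normal variable.

\begin{lemma}\label{model}
Let $\varphi$ be a real step function on $\R$ with finitely many steps, not almost
everywhere constant. For large $d$ there are simple polynomials $F_d$ on $\T^d$ with
$\|\varphi(X_d)-\E\varphi(\zeta)-F_d\|_2\to0$.
\end{lemma}

\begin{proof}
Let $Y_j=(2/d)^{1/2}\cos2\pi x_j$, and let $\mathcal M_d$ be the space of multilinear
polynomials in the $Y_j$. For fixed $s\in\R$,
\[
e^{-s^2/2}\prod_j(1+isY_j)
=e^{isX_d}\exp\Bigl(\frac{s^2}2\Bigl(\sum_jY_j^2-1\Bigr)+O(d^{-1/2})\Bigr).
\]
The sum $\sum Y_j^2$ is at most $2$ and tends to $1$ in probability. So the
$L_2$-distance from $e^{isX_d}$ to $\mathcal M_d$ tends to $0$.

Finite linear combinations $\psi$ of the functions $e^{is\,\cdot}$ are dense in the
Gaussian $L_2$-space. By the central limit theorem,
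$\|(\varphi-\psi)(X_d)\|_2\to\|(\varphi-\psi)(\zeta)\|_2$. Hence the distance from
$\varphi(X_d)$ to $\mathcal M_d$ tends to $0$ as well.

Let $F_d$ be the orthogonal projection of $\varphi(X_d)$ onto $\mathcal M_d$, minus its
mean; that mean tends to $\E\varphi(\zeta)$. Then $F_d$ is real and even, and nonzero
for large $d$. Its frequencies lie in $\{0,\pm1\}^d\setminus\{0\}$, which is a simple
set.
\end{proof}

The next lemma matches the amplitudes and the phases which stationary phase will
produce.

\begin{lemma}\label{forms}
Let $F=\sum_{a\in A}f_ae(\ip a\cdot)$ and $G=\sum_{b\in B}g_be(\ip b\cdot)$ be simple
polynomials on $\T^d$. After an arbitrarily small change of the coefficients, keeping
$F$ and $G$ simple, there are $k$, numbers $U,V>0$, and vectors
$\al_c,\beta_c\in\R^d$ $(1\le c\le k)$ such that for all $a\in A$ and $b\in B$
\begin{gather}
\prod_{c=1}^k|\ip a{\al_c}|=Uf_a^2,\qquad
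\prod_{c=1}^k|\ip b{\beta_c}|=Vg_b^2,\label{amplitude}\\
\prod_{c=1}^k e\Bigl(\tfrac18\sgn\bigl(\ip a{\al_c}\ip b{\beta_c}\bigr)\Bigr)
=\sgn(f_ag_b).\label{phase}
\end{gather}
Moreover, $\ip\omega{\al_1}\ne0$ and $\ip\omega{\beta_1}\ne0$ for all
$\omega\in\Z^d\setminus\{0\}$.
\end{lemma}

\begin{proof}
Write $A=\{\pm a_1,\dots,\pm a_r\}$ and $B=\{\pm b_1,\dots,\pm b_s\}$. Fix $\al_0$
orthogonal to no element of $A$, and $\beta_0$ orthogonal to no element of $B$. Since
$A$ is simple, there are $w_j$ with $\ip{a_i}{w_j}=0$ exactly when $i=j$. Choose $z_j$
with $\ip{a_j}{z_j}=1$, and put
\[
\al_j'=w_j+\delta z_j,\qquad \al_j''=w_j+\delta t_jz_j ,
\]
where $\delta>0$ is small and $t_j\ne0$ will be chosen below. Define $\beta_j'$ and
$\beta_j''$ from $B$ in the same way.

The list of pairs $(\al_c,\beta_c)$ consists of two copies of each of
\[
(\al_j',\beta_0),\ (\al_j'',-\beta_0)\quad(j\le r),\qquad
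(\al_0,\beta_j'),\ (-\al_0,\beta_j'')\quad(j\le s).
\]
For signs $\sigma',\sigma''$ we have $e((2\sigma'-2\sigma'')/8)=\sigma'\sigma''$. Thus
the four pairs belonging to $a_j$ contribute $\sgn(\ip a{\al_j'}\ip a{\al_j''})$ to the
product in (\ref{phase}), and similarly for $b_j$. Set
\[
R(a)=\ip a{\al_0}^{2s}\prod_{j\le r}\ip a{\al_j'}\ip a{\al_j''},\qquad
S(b)=\ip b{\beta_0}^{2r}\prod_{j\le s}\ip b{\beta_j'}\ip b{\beta_j''}.
\]
These are even functions. The products in (\ref{amplitude}) equal $R(a)^2$ and
$S(b)^2$, and the product in (\ref{phase}) equals $\sgn(R(a)S(b))$.

As $\delta\to0$,
\[
\delta^{-2}R(a_j)\longrightarrow
t_j\ip{a_j}{\al_0}^{2s}\prod_{i\ne j}\ip{a_j}{w_i}^2 .
\]
Choose $t_j$ so that this limit is $f_{a_j}$, and treat $S$ likewise. For small
$\delta$, (\ref{phase}) holds, and (\ref{amplitude}) holds with $U=V=\delta^4$ up to
factors arbitrarily close to $1$. Perturb $\al_1$ and $\beta_1$ slightly so that each
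has rationally independent coordinates; no sign changes. Finally, redefine $|f_a|$ and
$|g_b|$ by (\ref{amplitude}).
\end{proof}

For $a\in\Z^d$ and $x=(x_1,\dots,x_k)\in(\T^d)^k$ write
$\ip ax=(\ip a{x_c})_{c\le k}\in\T^k$. The same notation is used for $x\in(\Z^d)^k$.
We have to fill $\T^k$ with boxes whose centers depend linearly on $a$. For this we use
the following form of the Frankl--R\"odl--Pippenger theorem, due to Kahn [Kn].

\medskip
{\em For every $r$ and $\gamma>0$ there is $\delta>0$ with the following property.
Suppose that the edges of an $r$-uniform hypergraph carry nonnegative weights, of total
$w$. Suppose that the edges through any vertex weigh at most $1$ altogether, and those
through any two distinct vertices at most $\delta$. Then there are at least
$(1-\gamma)w$ pairwise disjoint edges.}

\begin{lemma}\label{packing}
Let $A\subset\Z^d$ be simple, let $u_{a,c}=u_{-a,c}>0$ for $a\in A$, $1\le c\le k$, and
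let $\ep>0$. For every sufficiently large integer $M$ there are
$\rho_1,\dots,\rho_k>0$ and $x^1,\dots,x^M\in(\T^d)^k$ such that the closed boxes
\[
\ip a{x^m}+\prod_{c=1}^k\bigl[-\tfrac12\rho_cu_{a,c},\tfrac12\rho_cu_{a,c}\bigr]
\subset\T^k\qquad(m\le M,\ a\in A)
\]
have sides at most $1/2$, are pairwise disjoint, and have total measure at least
$1-\ep$.
\end{lemma}

\begin{proof}
Write $A=\{\pm a_1,\dots,\pm a_r\}$, and fix a small $\gamma>0$ with
$(1-4\gamma)(1+\gamma)^{-k}\ge1-\ep$. For large $L$ there are distinct odd primes
$\ell_{j,c}$ with
\[
Lu_{a_j,c}<\ell_{j,c}<(1+\gamma)Lu_{a_j,c},
\]
and the $a_j$ are nonzero and pairwise independent modulo each of them. Fix these
primes and put $L_c=\prod_j\ell_{j,c}$. In this proof $p$ denotes a further prime
tending to infinity, and implied constants do not depend on $p$.

\smallskip
{\em Cells and slots.} The cubes of side $1/p$ centered at the points of $\T_p^k$ are
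called {\em cells}. Let $\Gamma_j\subset\T^k$ be the product over $c$ of the cyclic
groups generated by $\ell_{j,c}/(pL_c)$. The open boxes with sides
$\ell_{j,c}/(pL_c)$ centered at the points of $\Gamma_j$ are called {\em $j$-slots}.
They tile $\T^k$ up to a null set. Each lies in a single cell, because
$L_c/\ell_{j,c}$ is odd. Put
\[
K=\Bigl(\sum_j|\Gamma_j|^{-1}\Bigr)^{-1},\qquad \pi_j=K/|\Gamma_j|,\qquad
\Pi=\prod_j\pi_j .
\]
The $\pi_j$ have sum $1$ and do not depend on $p$, while $K$ is a fixed multiple of
$p^k$.

Let $Z$ be the group of those $x\in\prod_c\T_{pL_c}^d$ for which
$s_j(x):=\ip{a_j}x$ belongs to $\Gamma_j$ for every $j$. By the Chinese remainder
theorem, $Z$ is the direct product of $(\T_p^d)^k$ and of the hyperplanes
$a_j^\perp\subset(\Z/\ell_{j,c}\Z)^d$. Let $y_j(x)$ be the cell containing $s_j(x)$.
Pairwise independence of the $a_j$ has two consequences for $x$ uniform in $Z$. First,
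$s_j(x)$ is uniform in $\Gamma_j$. Second, if $i\ne j$, then
\begin{equation}\label{uniform}
\text{given $s_j(x)$, the cell $y_i(x)$ is uniform among the $p^k$ cells.}
\end{equation}
Indeed, the $p$-components of $s_i(x)$ and $s_j(x)$ are uniform, and are independent of
each other and of the remaining components of $x$. In particular, the $2r$ cells
$\pm y_j(x)$ are distinct with probability $1-O(p^{-k})$.

\smallskip
{\em A random coloring.} Color the pairs $\{y,-y\}$ of nonzero cells independently,
using color $j$ with probability $\pi_j$. Call $x$ {\em admissible} if the cells
$\pm y_j(x)$ are distinct and $y_j(x)$ has color $j$ for each $j$. The expected number
of admissible points is $(1-O(p^{-k}))\Pi|Z|$.

Put $\Delta=\Pi|Z|/K$. Call an admissible $x$ {\em good} if, for each $j$, at most
$(1+\gamma)\Delta$ admissible points $x'$ have $s_j(x')=s_j(x)$.

Fix $x$ and $j$, and condition on $x$ being admissible. The set
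$Z'=\{x':s_j(x')=s_j(x)\}$ has $|Z|/|\Gamma_j|=\Delta\pi_j/\Pi$ elements. By
(\ref{uniform}), for all but a proportion $O(p^{-k})$ of the $x'\in Z'$ the cells
$\pm y_i(x')$, $i\ne j$, avoid the cells belonging to $x$. Such an $x'$ is admissible
with probability at most $\Pi/\pi_j$. In the same way, for all but a proportion
$O(p^{-k})$ of the pairs $x',x''\in Z'$, the cells $\pm y_i(x')$, $i\neq j$, avoid the
cells $\pm y_i(x'')$, $i\ne j$. For such a pair the two admissibility events are
independent.

Thus the proportion of admissible points in $Z'$ has mean at most
$\Pi/\pi_j+O(p^{-k})$ and variance $O(p^{-k})$. By Chebyshev's inequality, an
admissible $x$ is good with conditional probability $1-O(p^{-k})$. We may therefore fix
a coloring with at least $(1-O(p^{-k}))\Pi|Z|$ good points.

\smallskip
{\em The matching.} Take as vertices the pairs of opposite $j$-slots lying in cells of
color $j$, for all $j$. Different vertices occupy disjoint subsets of $\T^k$. A good
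point $x$ determines the edge formed by the $r$ pairs of $j$-slots centered at
$\pm s_j(x)$. Let it contribute the weight $1/(2(1+\gamma)\Delta)$ to this edge.

By goodness, the weight at a vertex is at most $1$. By (\ref{uniform}), the weight at
two distinct vertices is $O(p^{-k})$. The total weight is at least
$(1-o(1))K/(2(1+\gamma))$. For large $p$, Kahn's theorem gives at least
$(1-3\gamma)K/2$ disjoint edges.

The ratio of consecutive primes tends to $1$. So for every large $M$ we can choose $p$
with $(1-4\gamma)K/2\le M\le(1-3\gamma)K/2$. Keep $M$ disjoint edges, coming from
$x^1,\dots,x^M$. The slots of one edge have measure $2\sum_j|\Gamma_j|^{-1}=2/K$, so
all the slots together have measure at least $1-4\gamma$. With $\rho_c=L/(pL_c)$, each
box in the statement lies inside the concentric slot and fills a proportion at least
$(1+\gamma)^{-k}$ of it.
\end{proof}

The last lemma is the method of stationary phase.

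\begin{lemma}\label{wave}
Let $0<|u|,|v|\le1/2$ and $y\in\T$. Put
\[
w_N(\xi)=N^{-1/2}\sum_{|s|<N|v|/2}e\Bigl(s(\xi-y)-\frac{us^2}{2Nv}\Bigr),
\]
the sum being over integers. For $|z|\le|u|/2$ put
\[
w_N^0(y+z)=\Bigl|\frac vu\Bigr|^{1/2}
e\Bigl(\frac{Nvz^2}{2u}-\frac{\sgn(uv)}8\Bigr),
\]
and let $w_N^0=0$ elsewhere. Then $\|w_N-w_N^0\|_2\to0$, both on $\T$ and on $\T_N$.
\end{lemma}

\begin{proof}
Let $|z|\le(1-\gamma)|u|/2$. On the range of summation, the phase $sz-us^2/(2Nv)$ has a
monotone derivative of modulus at most $1/2$. So the sum differs from the corresponding
integral by $O(1)$ [T, Lemma~4.8]. The stationary point $Nvz/u$ lies inside the range,
and at the endpoints the derivative has modulus at least $\gamma|u|/2$. Hence the
integral differs by $O_{\gamma,u}(1)$ from the Fresnel integral over $\R$, which equals
$N^{1/2}w_N^0(y+z)$.

Thus $w_N-w_N^0\to0$ uniformly on this smaller interval. On either group, Parseval's
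identity gives $\|w_N\|_2^2\to|v|$, and also $\|w^0_N\|_2^2\to|v|$. So outside the
smaller interval both functions have squared norm $\gamma|v|+o(1)$. Let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{construction}]
Put $\sigma=\sqrt{\theta(1-\theta)}$ and let $\ep>0$ be small. Implied constants in
$O(\ep)$ and $O(\sqrt\ep)$ depend only on $\theta$. All data are chosen before $N$, and
$o(1)$ refers to $N\to\infty$.

\smallskip
{\bf (a)} {\em The data.} Let $\Omega=\{x\in\T^d:X_d(x)\ge t_0\}$, where $t_0$ is chosen
so that $\zeta\ge t_0$ with probability $\theta$. This set is symmetric, and its
boundary is a null set. The law $\nu$ is a limit, in the distance $W$, of finitely
supported laws of mean $0$ and variance $1$. Each of these is the law of a step
function of $\zeta$. Lemma~\ref{model} therefore gives $d$ and simple polynomials
$F,G$ on $\T^d$ with
\begin{equation}\label{FG}
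\|1_\Omega-\theta-F\|_2<\ep,\quad \bigl|\|F\|_2-\sigma\bigr|<\ep,\quad
\|G\|_2=1,\quad W(G,\nu)<\ep .
\end{equation}
The first inequality implies that the measure of $\Omega$ is within $\ep$ of $\theta$.
We apply Lemma~\ref{forms} and renormalize $G$; this can be done preserving (\ref{FG}).

Now apply Lemma~\ref{packing}, with one and the same $M$, to $A$ with the numbers
$|\ip a{\al_c}|$ and to $B$ with the numbers $|\ip b{\beta_c}|$. Absorb the resulting
positive scale factors into the vectors $\al_c$ and $\beta_c$. This changes only the
constants $U$ and $V$. Write $u_{a,c}=\ip a{\al_c}$ and $v_{b,c}=\ip b{\beta_c}$. We
obtain points $x^m,y^m\in(\T^d)^k$ and two families of disjoint closed boxes,
\begin{align*}
Q_{m,a}&=\ip a{x^m}+\{z:|z_c|\le|u_{a,c}|/2\text{ for all }c\},\\
Q'_{m,b}&=\ip b{y^m}+\{z:|z_c|\le|v_{b,c}|/2\text{ for all }c\}.
\end{align*}
By (\ref{amplitude}), their total measures are
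\begin{equation}\label{measures}
\mu=MU\|F\|_2^2\in[1-\ep,1],\qquad \mu'=MV\in[1-\ep,1].
\end{equation}

\smallskip
{\bf (b)} {\em The sets.} Lift $y^m$ to $(\R^d)^k$, and let $\tau^m\in(\Z^d)^k$ be a
nearest integer point to $Ny^m$. Let $I$ be the set of all points
\[
t=\ip b{\tau^m}+s,\qquad m\le M,\quad b\in B,\quad s\in\Z^k,\quad
|s_c|<N|v_{b,c}|/2 .
\]
Modulo $1$, the point $t/N$ is within $O(1/N)$ of $Q'_{m,b}$. So for large $N$ all these
points are distinct modulo $N$, and $|I|=(\mu'+o(1))N^k$. For $t$ as above define
\[
\Phi(t)=\sum_{c=1}^k\Bigl(s_c\,x^m_c+\frac{s_c^2}{2Nv_{b,c}}\,\al_c\Bigr)\in\T^d,
\qquad \La=\{t\in I:\Phi(t)\in\Omega\}.
\]
Replacing $(b,s)$ by $(-b,-s)$ shows that $I=-I$ and $\Phi(-t)=-\Phi(t)$. Hence $\La$
is symmetric.

The points $\Phi(t)$, $t\in I$, become equidistributed in $\T^d$. To see this, fix
$m$, $b$ and $\omega\in\Z^d\setminus\{0\}$. The sum over $s$ of
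$e(\ip\omega{\Phi(t)})$ is a product of $k$ sums. In the first of them the phase has
second derivative $\ip\omega{\al_1}/(Nv_{b,1})$, a fixed nonzero multiple of $1/N$. By
van der Corput's estimate [T, Theorem~5.9], that sum is $O(N^{1/2})$ whatever the linear
term. So Weyl's criterion applies.

It follows that $|\La|=(\theta+O(\ep))N^k$ for large $N$, which gives (i). By (\ref{FG})
it also follows that
\[
\sum_{t\in I}\bigl(1_\La(t)-\theta-F(\Phi(t))\bigr)^2\le\ep^2N^k .
\]
Put
\[
J(\xi)=N^{-k/2}\sum_{t\in I}F(\Phi(t))\,e(t\cdot\xi).
\]
By Parseval's identity, on both $\T^k$ and $\T_N^k$,
\begin{equation}\label{HJ}
\|\sigma H-J\|_2\le\ep .
\end{equation}

\smallskip
{\bf (c)} {\em The transform.} Since $F$ is even,
$F(\Phi)=\sum_af_ae(-\ip a\Phi)$. Substituting this gives
\[
J(\xi)=\sum_{m,a,b}f_a\,e\bigl(\ip b{\tau^m}\cdot\xi\bigr)
\prod_{c=1}^k w_{N;m,a,b,c}(\xi_c),
\]
where $w_{N;m,a,b,c}$ is the function $w_N$ of Lemma~\ref{wave} with $u=u_{a,c}$,
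$v=v_{b,c}$ and $y=\ip a{x^m_c}$. The number of terms does not depend on $N$. So
replacing each $w_N$ by $w_N^0$ changes $J$ by $o(1)$ in $L_2$, on either group.

After this replacement, the term $(m,a,b)$ vanishes outside $Q_{m,a}$. For
$\xi=\ip a{x^m}+z\in Q_{m,a}$ put
\[
\Psi(\xi)=\sum_{c=1}^k\Bigl(\xi_c\,\tau^m_c+\frac{Nz_c^2}{2u_{a,c}}\,\beta_c\Bigr)
\in\T^d .
\]
By (\ref{amplitude}) and (\ref{phase}), the value of the term at $\xi$ is
\[
f_a\cdot\Bigl(\frac VU\Bigr)^{1/2}\frac{|g_b|}{|f_a|}\cdot\sgn(f_ag_b)\cdot
e(\ip b{\Psi(\xi)})
=\Bigl(\frac VU\Bigr)^{1/2}g_b\,e(\ip b{\Psi(\xi)}).
\]
Now sum over $b$. Let $h=G\circ\Psi$ on the disjoint boxes $Q_{m,a}$, and $h=0$
elsewhere. We obtain
\begin{equation}\label{Jh}
\|J-(V/U)^{1/2}h\|_2=o(1).
\end{equation}
By (\ref{measures}) and (\ref{FG}), $(V/U)^{1/2}=\|F\|_2(\mu'/\mu)^{1/2}=\sigma+O(\ep)$.

It remains to find the law of $h$. For $\omega\in\Z^d\setminus\{0\}$, the phase
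$\ip\omega{\Psi(\xi)}$ on $Q_{m,a}$ is a sum of functions of the separate coordinates.
As a function of $N\xi_1$, it has second derivative $\ip\omega{\beta_1}/(Nu_{a,1})$. As
in (b), using [T, Lemma~4.4] in the case of integrals, $\Psi$ becomes equidistributed
on $Q_{m,a}$ and on $Q_{m,a}\cap\T_N^k$.

So on both groups the law of $h$ tends to the mixture of the law of $G$, with weight
$\mu$, and the point mass at $0$, with weight $1-\mu$. Since $|h|\le\|G\|_\infty$ and
$\|G\|_2=1$, we get $W(h,\nu)\le\ep+\sqrt\ep+o(1)$. Together with (\ref{HJ}) and
(\ref{Jh}), this gives $W(H,\nu)=O(\sqrt\ep)$ for large $N$. Taking $\ep$ small enough
proves (ii).
\end{proof}

\section{The lower estimates}

We first pass from Proposition~\ref{construction} to the circle. There the density
$\theta$ is taken small, so that the term $\theta D_I$ is negligible.

\begin{proof}[Proof of Theorem~\ref{laws}]
Fix a small $\theta>0$, and apply Proposition~\ref{construction} with $\eta=\theta^2$.
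In this proof the implied constants are absolute. Given a large $n$, choose $N$ with
$\theta N^k=(1+o(1))n$. Then $|\La|=(1+O(\theta))n$, and on $\T^k$
\[
n^{-1/2}D_\La=\bigl(\sqrt{1-\theta}+o(1)\bigr)H+\theta n^{-1/2}D_I .
\]
The last term has $L_2$-norm at most $\theta(N^k/n)^{1/2}=O(\sqrt\theta)$. Hence
$W(n^{-1/2}D_\La,\nu)=O(\sqrt\theta)$.

Add or remove $O(\theta n)$ pairs $\pm t$, and the point $0$ if parity requires it, to
obtain a symmetric set of exactly $n$ elements, again called $\La$. By Parseval's
identity the estimate persists.

Let $\La^{(L)}\subset\Z$ be the image of $\La$ under $t\mapsto\sum_cL^{c-1}t_c$. For a
large integer $L$ this is a symmetric set of $n$ elements. The $j$th moment of a
Dirichlet kernel counts the $j$-tuples of frequencies with sum zero. So for each $j$
and all large $L$, the $j$th moments of $D_{\La^{(L)}}$ and $D_\La$ agree. All these
functions are bounded by $n$. Therefore the law of $D_{\La^{(L)}}$ tends to that of
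$D_\La$ as $L\to\infty$.

Thus for every large $n$ there is a symmetric $n$-element set $\La_n\subset\Z$ with
$W(n^{-1/2}D_{\La_n},\nu)=O(\sqrt\theta)$. Letting $\theta$ tend to $0$ sufficiently
slowly with $n$ proves the first assertion.

For the second, $n^{-1/2}D_{\La_n}$ always has $L_2$-norm $1$ and mean at most
$n^{-1/2}$ in modulus. So every weak limit has mean $0$ and variance at most $1$.
Conversely, let $\nu$ have mean $0$ and variance less than $1$. Mix it with mass $\ep$,
divided equally between two opposite points chosen so that the variance becomes $1$.
These laws tend weakly to $\nu$ as $\ep\to0$, and a diagonal choice completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\nu$ give mass $1/2$ to each of $\pm1$. Then
$\bigl|\|f\|_1-1\bigr|\le W(f,\nu)$ for every real $f$.

{\bf (a)} Theorem~\ref{laws} gives symmetric sets with
$\|D_{\La_n}\|_1=(1-o(1))\sqrt n$. By Lemma~\ref{average},
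\[
\la(E_{\La_n})\ge\la(E_{\La_n},C(\T))=\|D_{\La_n}\|_1 .
\]
The upper bound is the Kadec--Snobar theorem.

{\bf (b)} In view of Proposition~\ref{upper}, only the lower bound is needed. Apply
Proposition~\ref{construction} with $\theta=2/(q+2)$ and a small $\eta$. Implied
constants now depend on $p$. Given a large $n$, choose an odd $N$ with
$\theta N^k=(1+o(1))n$. Let $\Gamma=\T_N^k$, and regard $\La$ and $I$ as subsets of
$(\Z/N\Z)^k$.

The sum of all characters of $\Gamma$ has $L_1$-norm $1$. It differs from $D_I$ by at
most $(\eta N^k)^{1/2}$ in $L_2$. Since $\|H\|_1\ge1-\eta$, we get for large $n$
\[
\|D_\La\|_{L_1(\Gamma)}
\ge(1-\eta)\sqrt{\theta(1-\theta)N^k}-\theta\bigl(1+\sqrt{\eta N^k}\bigr)
\ge\bigl(\sqrt{1-\theta}-O(\sqrt\eta)\bigr)\sqrt n .
\]
As before, changing $O(\eta n)$ elements makes $\La$ a symmetric set of size exactly
$n$ and preserves this estimate. Since $|\Gamma|=(1+o(1))n/\theta$,
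Lemma~\ref{average} yields
\[
\la(E_\La,L_p(\Gamma))
\ge\bigl(\theta^{1/q}(1-\theta)^{1/2}-O(\sqrt\eta)\bigr)n^{1/2-1/q}
=\bigl(c_p-O(\sqrt\eta)\bigr)n^{|1/2-1/p|}.
\]
Letting $\eta$ tend to $0$ sufficiently slowly with $n$ finishes the proof.
\end{proof}

\noindent{\bf Remark\ }
The proof identifies the shape of the kernels which give the bound in (b). A proportion
$2/(q+2)$ of the squared $L_2$-norm sits at the origin, and elsewhere the modulus is
nearly constant in the $L_2$ sense. As $q\to\infty$ this proportion tends to $0$, in
agreement with (a).

\medskip
\noindent{\bf Example\ }
Some values in Theorem~\ref{main} are listed below; the middle column gives the
asymptotic ratio $|\Gamma|/n$ in the construction.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
ambient space & $|\Gamma|/n$ & largest projection constant\\
\hline\hline
$L_3$, $L_{3/2}$ & $5/2$ & $(0.570\ldots+o(1))\,n^{1/6}$\\
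$L_4$, $L_{4/3}$ & $3$ & $((4/27)^{1/4}+o(1))\,n^{1/4}$\\
$L_6$, $L_{6/5}$ & $4$ & $(0.687\ldots+o(1))\,n^{1/3}$\\
$C(\T)$, invariant subspaces & $\infty$ & $(1-o(1))\,n^{1/2}$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{KMMP}

\bibitem[A]{A} C. Aistleitner, On a problem of Bourgain concerning the $L^1$-norm of
exponential sums, {\em Math. Z.} 275 (2013), 681--688.

\bibitem[B]{B} J. Bourgain, On the spectral type of Ornstein's class one
transformations, {\em Israel J. Math.} 84 (1993), 53--63.

\bibitem[CL]{CL} B. L. Chalmers and G. Lewicki, A proof of the Gr\"unbaum conjecture,
{\em Studia Math.} 200 (2010), 103--129.

\bibitem[DL]{DL} B. Der\c egowska and B. Lewandowska, A simple proof of the Gr\"unbaum
conjecture, {\em J. Funct. Anal.} 285 (2023), 109950.

\bibitem[DL2]{DL2} B. Der\c egowska and B. Lewandowska, Maximal projection constants and
extremal vector configurations: some conjectures and examples, arXiv:2608.08695.

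\bibitem[EA]{EA} e. H. el Abdalaoui, Ergodic Banach problem, flat polynomials and
Mahler's measures with combinatorics, arXiv:1508.06439.

\bibitem[K]{K} H. K\"onig, Spaces with large projection constants, {\em Israel J.
Math.} 50 (1985), 181--188.

\bibitem[Ka]{Ka} J.-P. Kahane, Sur les polyn\^omes \`a coefficients unimodulaires,
{\em Bull. London Math. Soc.} 12 (1980), 321--342.

\bibitem[KLL]{KLL} H. K\"onig, D. R. Lewis and P.-K. Lin, Finite dimensional projection
constants, {\em Studia Math.} 75 (1983), 341--358.

\bibitem[KMMP]{KMMP} H. Kumar, B. Mohar, S. A. Mojallal and S. Pragada, Stability of
maximal relative projection constants, arXiv:2609.03200.

\bibitem[Kn]{Kn} J. Kahn, A linear programming perspective on the
Frankl--R\"odl--Pippenger theorem, {\em Random Structures Algorithms} 8 (1996),
149--157.

\bibitem[KS]{KS} M. I. Kadec and M. G. Snobar, Certain functionals on the Minkowski
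compactum, {\em Mat. Zametki} 10 (1971), 453--457.

\bibitem[KT]{KT} H. K\"onig and N. Tomczak-Jaegermann, Norms of minimal projections,
{\em J. Funct. Anal.} 119 (1994), 253--280.

\bibitem[L]{L} D. R. Lewis, Finite dimensional subspaces of $L_p$, {\em Studia Math.}
63 (1978), 207--212.

\bibitem[O]{O} OpenAI, preprints on flat real Littlewood polynomials, 2026 (cited from
memory).

\bibitem[R]{R} W. Rudin, Projections on invariant subspaces, {\em Proc. Amer. Math.
Soc.} 13 (1962), 429--432.

\bibitem[S]{S} A. Sobczyk, Projections in Minkowski and Banach spaces, {\em Duke Math.
J.} 8 (1941), 78--106.

\bibitem[SZ]{SZ} R. Salem and A. Zygmund, On lacunary trigonometric series, {\em Proc.
Nat. Acad. Sci. USA} 33 (1947), 333--338.

\bibitem[T]{T} E. C. Titchmarsh, {\em The Theory of the Riemann Zeta-Function}, 2nd ed.,
Oxford University Press, 1986.

\bibitem[V]{V} B. Varadarajan, Exact Weyl--Heisenberg SICs from ghost-guided algebraic
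reconstruction, arXiv:2612.04533.

\bibitem[W]{W} P. Wojtaszczyk, {\em Banach Spaces for Analysts}, Cambridge University
Press, 1991.

\end{thebibliography}

\end{document}
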